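\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ima}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}
\title[Sum Rules and Sobolev Potentials]{Sum Rules and Spectral Measures of Schr\"odinger Operators with Sobolev Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

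\begin{abstract}
For every $s\geq-1$, we characterize the spectral measures of half-line Schr\"odinger operators with potential in $H^s$. When $s=0$, the four conditions of Killip and Simon are replaced by a single exact sum rule.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Our subject is the map that sends a potential on the half-line to its spectral measure. Killip and Simon \cite{KS2} found the image of $L^2$ under this map. We will find the image of the Sobolev space $H^s$ for every $s\geq -1$. First we fix notation.

Potentials are real, $H^s$ is the space of restrictions to $(0,\infty)$ of elements of $H^s(\bbR)$, and $\|\cdot\|$ is the norm of $L^2=H^0$. For $V\in H^{-1}$, the operator
\[
H=-\frac{d^2}{dx^2}+V
\]
with a Dirichlet condition at the origin is defined as a form sum. It is bounded below and limit point at infinity. Weyl theory applies once $\psi'$ is replaced by $\psi^{[1]}=\psi'-\tau\psi$, where $\tau\in L^2_\loc[0,\infty)$ is a primitive of $V$; see \cite{EGNT,LSW}. For $z\notin\sigma(H)$, let $\psi(x,z)$ be the $L^2$ solution of $-\psi''+V\psi=z\psi$ with $\psi(0,z)=1$. The $m$-function and the spectral measure $\rho$ are given by
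\begin{equation}\label{m}
m(z)=\psi^{[1]}(0,z)=c+\int\Bigl[\frac1{E-z}-\frac{E}{1+E^2}\Bigr]\,d\rho(E).
\end{equation}
The choice of $\tau$ affects only the real constant $c$. When $V$ is locally integrable, we take $\tau(0)=0$.

The free measure is $d\rho_0=\pi^{-1}\chi_{(0,\infty)}\sqrt E\,dE=\frac2\pi k^2\,dk$, where $E=k^2$. For any locally finite positive measure $\rho$ on $\bbR$, we write
\[
d\rho=\delta\,d\rho_0+d\rho_\sing,\qquad \rho_\sing\perp\rho_0 .
\]
In particular, $\rho_\sing$ includes all the mass on $(-\infty,0]$. Let $\nu$ be the measure $\frac{\pi}{2k}\,d(\rho-\rho_0)$ written in the variable $k>1$, and let $\nu^*(k)=\sup_{0<t\leq1}|\nu|([k-t,k+t])/2t$. The result we will extend is the following.

\begin{theorem}[Killip--Simon \cite{KS2}]\label{T:KS}
A positive measure $\rho$ is the spectral measure of some $V\in L^2$ if and only if
\begin{enumerate}
\item {\rm(Weyl)} $\supp\rho=[0,\infty)\cup\{E_j\}$, where $E_1<E_2<\dots<0$ can accumulate only at $0$;
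\item {\rm(Normalization)} $\int\log[1+(\nu^*(k)/k)^2]\,k^2\,dk<\infty$;
\item {\rm(Lieb--Thirring)} $\sum_j|E_j|^{3/2}<\infty$;
\item {\rm(Quasi-Szeg\H{o})} $\int\log[\frac14\delta+\frac12+\frac14\delta^{-1}]\,d\rho_0<\infty$.
\end{enumerate}
\end{theorem}

Our statement involves the sine transform,
\[
\widehat f(k)=\int_0^\infty f(x)\sin(2kx)\,dx,\qquad \|f\|^2=\frac4\pi\int_0^\infty|\widehat f(k)|^2\,dk .
\]
For $-1\leq s<\frac12$, it maps $H^s$ onto $L^2((1+k^2)^s\,dk)$; see \cite{LM} for the facts about $H^s$ that we use. We also need the functions
\[
\phi(t)=t-1-\log t,\qquad h(t)=\sgn(1-t)\sqrt{2\phi(t)}\qquad(t>0),
\]
with $\phi(0)=\infty$. Note that $h$ is real analytic, $h'<0$, and $h(t)=1-t+O((1-t)^2)$ near $t=1$. Here is the main result.

\begin{theorem}\label{T:main}
Let $s\geq-1$. A locally finite positive measure $\rho$ on $\bbR$ is the spectral measure of some $V\in H^s$ if and only if
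\begin{enumerate}
\item {\rm(Lieb--Thirring)} $\supp\rho\cap(-\infty,0)$ is a finite or countable set $\{E_j\}$ with $\sum_j|E_j|^{3/2}<\infty$;
\item {\rm(Singular Part)} $\int(1+|E|)^s\,d\rho_\sing(E)<\infty$;
\item {\rm(Entropy)} $\delta>0$ a.e., and $k\,h(\delta(k^2))=\widehat Q(k)$ for some $Q\in H^s$.
\end{enumerate}
Moreover, for every $V\in L^2$,
\begin{equation}\label{L2}
\tfrac14\int_0^\infty V^2\,dx=\int(\delta-1-\log\delta)\,d\rho_0+\rho_\sing(\bbR)+\tfrac43\sum_j|E_j|^{3/2}.
\end{equation}
\end{theorem}

\begin{remarks}
1. For $s<\frac12$, condition (iii) says that $\int(1+E)^s\phi(\delta)\,d\rho_0<\infty$. Thus $\rho$ comes from an $L^2$ potential precisely when the right side of \eqref{L2} is finite. This class of measures is of course the one in Theorem~\ref{T:KS}, but the maximal function has disappeared and the equivalence has become an identity.

2. To first order in $V$, one has $Q=V$, and the first term on the right of \eqref{L2} equals $\frac14\|Q\|^2$. So \eqref{L2} is a nonlinear Plancherel formula.

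3. For $s\geq\frac12$, condition (iii) is no longer a condition on size alone, because $\widehat Q$ feels the boundary values of $Q$. If $s-\frac12$ is not an even integer, it says that $\int\phi(\delta)\,d\rho_0<\infty$ and that, for some real $a_j$,
\[
\int_1^\infty\Bigl|h(\delta(k^2))-\sum_{1\leq j<s/2+3/4}a_jk^{-2j}\Bigr|^2k^{2s+2}\,dk<\infty .
\]
The theorem itself has no exceptional values of $s$.

4. Taking $\rho=\rho_0+\mu$ shows that a singular measure $\mu$ on $[0,\infty)$ is the embedded singular part for some $V\in H^s$ if and only if $\int(1+E)^s\,d\mu<\infty$. For such $\rho$, \eqref{L2} reads $\|V\|^2=4\mu(\bbR)$. For example, a mass of size $3$ at $E=0$ gives $V=-2[\log(1+x^3)]''$, and $\|V\|^2=12$.

5. The scale ends naturally at $s=-1$. Below that, the spectral data do not depend continuously on $V$, even among test functions; see the end of Section~\ref{s2}. We do not treat other boundary conditions or periodic backgrounds.
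\end{remarks}

Theorem~\ref{T:main} will be deduced from a sum rule that holds at the bottom of the scale. Let $\cN(E)\in[0,\infty]$ be the number of points of $\supp\rho$ in $(-\infty,E)$, and define a positive measure by
\begin{equation}\label{Sigma}
d\Sigma=\phi(\delta)\,d\rho_0+d\rho_\sing+2\sqrt{|E|}\,\cN(E)\chi_{(-\infty,0)}(E)\,dE .
\end{equation}
Its total mass is the right side of \eqref{L2}.

\begin{theorem}\label{T:sum}
A locally finite positive measure $\rho$ on $\bbR$ is the spectral measure of some $V\in H^{-1}$ if and only if
\begin{equation}\label{fin}
\int\frac{d\Sigma(E)}{1+|E|}<\infty .
\end{equation}
For every $V\in H^{-1}$ and every $\kappa>0$ with $-\kappa^2<\inf\supp\rho$,
\begin{equation}\label{sum}
\int_0^\infty\Bigl[\frac{\psi'(x,-\kappa^2)}{\psi(x,-\kappa^2)}+\kappa\Bigr]^2dx=\int\frac{d\Sigma(E)}{E+\kappa^2}.
\end{equation}
\end{theorem}

Killip and Simon point out two obstacles to using half-line sum rules: these contain $V(0)$ and $V'(0)$, and their integrands change sign. They therefore work with the whole-line sum rule. That rule involves the real part of $m$, and removing it is what produces the maximal function. We stay on the half-line and overcome both obstacles by combining the logarithm of the Weyl solution with $m$ itself; see \eqref{Phi}. The logarithm contributes $-\log\delta$, the $m$-function contributes $\delta-1$, and the sum is nonnegative.

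At higher regularity the boundary values return. Indeed, $\delta-1\sim-V(0)/2E$ for smooth $V$ of compact support, so the higher moments of $\Sigma$ can diverge. Our remedy is a sum rule relative to a WKB approximation, applied to one dyadic range of energies at a time.

Section~\ref{s2} treats the Riccati equation, Section~\ref{s3} a step-by-step sum rule, and Section~\ref{s4} semicontinuity. In Section~\ref{s5} we prove Theorem~\ref{T:sum} and the case $s\leq0$ of Theorem~\ref{T:main}. Sections~\ref{s6}--\ref{s8} are devoted to $s>0$.

The scheme of pairing a step-by-step sum rule with semicontinuity is due to Killip and Simon \cite{KS1,KS2}, with refinements by Simon and Zlato\v{s} \cite{SZ}. Deift and Killip \cite{DK} had used sum rules to show that $L^2$ potentials preserve the a.c.\ spectrum, and Rybkin \cite{Ryb} extended this to $H^{-1}$. Schimmer \cite{Sch} proved, for $V\in L^1\cap L^2$, the inequality that results from \eqref{L2} on dropping all contributions from $[0,\infty)$; thus \eqref{L2} identifies the deficit in his inequality. For Jacobi matrices, the entropy in sum rules was interpreted as a rate function by Gamboa, Nagel, and Rouault \cite{GNR}. The form $\int\phi(\delta)$ plus singular mass appears in Missaoui's work \cite{Mis} on block Jacobi operators.

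There are characterizations of Szeg\H{o} type for canonical systems and strings, due to Bessonov and Denisov \cite{BD} and to Eckhardt and Kostenko \cite{EK}. They concern different classes of coefficients. On a finite interval, spectral data have been characterized in Sobolev scales; see, for example, \cite{MO,HM}. Finally, we borrow three ideas from the theory of the KdV equation: the use of the Miura map in $H^{-1}$ \cite{KPST}, the recovery of $H^s$ norms by integrating over the spectral parameter \cite{KT,KVZ}, and the Gel'fand--Dikii recursion \cite{GD}.

\section{The Riccati Equation}\label{s2}

Wherever $\psi(x,-\kappa^2)\neq0$, the function $u=u_\kappa=\psi'/\psi+\kappa$ obeys
\begin{equation}\label{ric}
u'-2\kappa u+u^2=V.
\end{equation}
In this section we solve this equation for large $\kappa$. The $L^2$ solution of $v'-2\kappa v=f$ is
\[
K_\kappa f(x)=-\int_x^\infty e^{2\kappa(x-y)}f(y)\,dy .
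\]
By Young's inequality,
\begin{equation}\label{young}
\|K_\kappa f\|\leq\min\Bigl\{\frac{\|f\|}{2\kappa},\frac{\|f\|_1}{2\sqrt\kappa}\Bigr\},\qquad
\|K_\kappa f\|_\infty\leq\min\Bigl\{\frac{\|f\|}{2\sqrt\kappa},\|f\|_1\Bigr\}.
\end{equation}
The kernel of $K_\kappa^*K_\kappa$ is $(e^{-2\kappa|x-y|}-e^{-2\kappa(x+y)})/4\kappa$, the Dirichlet Green's function of $-d^2/dx^2+4\kappa^2$. From this and the sine transform of $e^{-2\kappa x}$, we get, for $f\in L^2$,
\begin{equation}\label{K}
\|K_\kappa f\|^2=\frac1\pi\int_0^\infty\frac{|\widehat f(k)|^2}{k^2+\kappa^2}\,dk,\qquad
K_\kappa f(0)=-\frac2\pi\int_0^\infty\frac{k\widehat f(k)}{k^2+\kappa^2}\,dk .
\end{equation}
The first formula extends to $f\in H^{-1}$. It shows that $\|K_\kappa f\|$ is an equivalent norm on $H^{-1}$ and that it decreases to $0$ as $\kappa\to\infty$.

\begin{proposition}\label{P:ric}
Let $V\in H^{-1}$, put $v_\kappa=K_\kappa V$, and suppose $\|v_{\kappa_0}\|\leq\frac14\sqrt{\kappa_0}$. Then $H\geq-\kappa_0^2$. For $\kappa>\kappa_0$, the map $u\mapsto v_\kappa-K_\kappa(u^2)$ is a $\frac12$-contraction of the ball $\|u\|\leq\frac12\sqrt\kappa$, its fixed point is $u_\kappa$, and
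\begin{equation}\label{uv}
\|u_\kappa-v_\kappa\|\leq\kappa^{-1/2}\|v_\kappa\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $\kappa\geq\kappa_0$, the contraction property follows from \eqref{young}. So does the bound $\|u\|\leq\frac43\|v_\kappa\|$ on the fixed point, which gives \eqref{uv}. The fixed point solves \eqref{ric}. Hence the form of $H+\kappa^2$ is $\|f'-(u-\kappa)f\|^2\geq0$, and $\exp\int_0^x(u-\kappa)\,dy$ solves the eigenvalue equation. This solution is in $L^2$, since $\int_0^xu=O(\sqrt x)$, so it is $\psi$.
\end{proof}

\begin{proposition}\label{P:cont}
Suppose $V_n\to V$ weakly in $H^{-1}$ and $\sup_n\|K_\kappa V_n\|\to0$ as $\kappa\to\infty$. Then the spectral measures $\rho_n$ are supported in a common half-line $[-\kappa_0^2,\infty)$ and converge vaguely to $\rho$.
\end{proposition}

\begin{proof}
A single $\kappa_0$ works in Proposition~\ref{P:ric} for $V$ and all the $V_n$. Fix $\kappa>\kappa_0$. We have
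\[
K_\kappa V_n=K_\lambda V_n+2(\kappa-\lambda)K_\kappa K_\lambda V_n .
\]
The first term is uniformly small when $\lambda$ is large. The second converges in $L^2_\loc$ for each $\lambda$, because $K_\kappa$ is locally compact. Thus $K_\kappa V_n\to K_\kappa V$ in $L^2_\loc$.

If $f_n$ is bounded in $L^2$ and $f_n\to f$ in $L^2_\loc$, then $K_\kappa(f_n^2)\to K_\kappa(f^2)$ pointwise and boundedly. So each iterate of the contraction, started at $0$, converges in $L^2_\loc$ as $n\to\infty$. The iterates approach the fixed points uniformly in $n$, and therefore $u_{n,\kappa}\to u_\kappa$ in $L^2_\loc$. It follows that $\psi_n\to\psi$ pointwise, with the majorant $e^{C\sqrt x-\kappa x}$. Since
\begin{equation}\label{mprime}
\|\psi(\cdot,-\kappa^2)\|^2=m'(-\kappa^2)=\int\frac{d\rho(E)}{(E+\kappa^2)^2},
\end{equation}
we get $m_n'\to m'$ on $(-\infty,-\kappa_0^2)$, and then off $[-\kappa_0^2,\infty)$ by Vitali's theorem. Hence $\Ima m_n\to\Ima m$ on $\bbC_+$, which implies vague convergence.
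\end{proof}

\begin{remark}
Let $0\neq\chi\in C_c^\infty(0,\infty)$, and define $V_n$ by \eqref{ric} with $\kappa=1$ and $u=\chi\cos nx$. Then $V_n\to\frac12\chi^2$ in $H^s$ for every $s<-1$, and \eqref{mprime} tends to $\frac12$. For the potential $\frac12\chi^2$, however, the maximum principle shows that \eqref{mprime} is strictly less than $\frac12$.
\end{remark}

\section{The Step-by-Step Sum Rule}\label{s3}

Here we prove a version of \eqref{sum} on finite intervals. The following lemma will identify the terms.

\begin{lemma}\label{L:rep}
Let $F$ be analytic on $\bbC\setminus[-a,\infty)$ and real on $(-\infty,-a)$, with $|F(z)|\leq C(1+|z|)^n/|\Ima z|$ and $F(x)\to0$ as $x\to-\infty$. Suppose that, as $\veps\downarrow0$, $\pi^{-1}\Ima F(E+i\veps)\,dE$ converges as a distribution to a positive measure $\mu$. Then $F(z)=\int(E-z)^{-1}\,d\mu(E)$, and the integral converges absolutely.
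\end{lemma}

\begin{proof}
The growth bound makes $\mu$ tempered. For large $j$, the two sides of
\begin{equation}\label{der}
F^{(j)}(z)=j!\int\frac{d\mu(E)}{(E-z)^{j+1}}
\end{equation}
have the same distributional jump across $\bbR$, so their difference is entire. It is bounded by a power of $1+|z|$ times a power of $|\Ima z|^{-1}$. By subharmonicity of the logarithm of its modulus, it is a polynomial. Thus \eqref{der} holds for all sufficiently large $j$.

If \eqref{der} holds for some $j\geq1$, then $F^{(j-1)}$ is monotone on $(-\infty,-a)$. Its limit at $-\infty$ must be $0$, because $F$ tends to $0$ there. Integrating from $-\infty$ and using Tonelli's theorem gives \eqref{der} for $j-1$. We descend in this way to $j=0$.
\end{proof}

Condition \eqref{fin} forces $\delta>0$ a.e.\ and $\cN(E)<\infty$ for $E<0$. It also forces $\cN$ to vanish near $-\infty$, where $|E|^{-1/2}$ is not integrable. So it implies the Weyl condition of Theorem~\ref{T:KS}.

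Let $H^t$ be the Dirichlet operator on $(t,\infty)$. We write $m^t=\psi^{[1]}(t,\cdot)/\psi(t,\cdot)$, $\rho^t$, $\delta^t$, $\cN^t$, and $\Sigma^t$ for the associated objects. Recall that $H^t$ has the same essential spectrum as $H$ and that $\inf\sigma(H^t)\geq\inf\sigma(H)$.

\begin{theorem}[Step-by-Step Sum Rule]\label{T:step}
Let $V$ belong to $H^{-1}$, or let it be a limit point potential in $L^2_\loc[0,\infty)$. Suppose \eqref{fin} holds. Then for $t>0$ and $\kappa>0$ with $-\kappa^2<\inf\supp\rho$,
\begin{equation}\label{step}
\int_0^tu_\kappa^2\,dx+\int\frac{d\Sigma^t(E)}{E+\kappa^2}=\int\frac{d\Sigma(E)}{E+\kappa^2}.
\end{equation}
\end{theorem}

\begin{proof}
Put $-a=\inf\supp\rho\leq0$. For $z\notin[-a,\infty)$, let $\kappa=\sqrt{-z}$ have positive real part. For such $z$ the function $\psi(\cdot,z)$ has no zeros, since a zero at $x$ would make $z$ an eigenvalue of $H^x$. The function
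\[
\ell(z)=\log\psi(t,z)=\int_0^t[m^x(z)+\tau(x)]\,dx
\]
is Herglotz. As $u=m^x+\tau+\kappa$, equation \eqref{ric} reads $u^2=2\kappa u-\partial_xm^x$. Therefore
\begin{equation}\label{Phi}
\Phi_t(z):=\int_0^tu^2\,dx=m(z)-m^t(z)+2\kappa\,\ell(z)-2tz .
\end{equation}

We now compute the boundary values of $\Ima\Phi_t$. Let $\varphi$ be the solution with $\varphi(0)=0$ and $\varphi^{[1]}(0)=1$. The product $\varphi(t,z)\psi(t,z)$ is the diagonal Green's function, so its argument lies in $(0,\pi)$ on $\bbC_+$. Also, $\varphi(t,\cdot)$ is entire with only real zeros. Hence $\Ima\ell$ is bounded on bounded subsets of $\bbC_+$. So the Herglotz measure of $\ell$ has a locally bounded density, and $\ell(E+i\veps)\to\ell(E+i0)$ in $L^2_\loc(\bbR)$.

For a.e.\ $E=k^2>0$, we have $\kappa=-ik$, and the constancy of the Wronskian of $\psi$ and $\overline\psi$ gives $\delta=|\psi(t,E+i0)|^2\delta^t$. Thus
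\[
\Ima(2\kappa\ell)=-2k\log|\psi(t,E+i0)|=k\log(\delta^t/\delta).
\]
Across $(-\infty,0)$, the function $\psi(t,\cdot)$ is meromorphic. It has simple poles at the eigenvalues of $H$ and simple zeros at those of $H^t$, and these cancel when they coincide. So for a.e.\ $E<0$,
\[
\Ima(2\kappa\ell)=2\pi\sqrt{|E|}\,[\cN(E)-\cN^t(E)].
\]
Adding the contribution $d\rho-d\rho^t$ of $m-m^t$, we see that $\Sigma^t$ is locally finite and that
\[
\pi^{-1}\Ima\Phi_t(E+i\veps)\,dE\to d\Sigma-d\Sigma^t .
\]

Now apply Lemma~\ref{L:rep} to $F(z)=\int(E-z)^{-1}\,d\Sigma-\Phi_t(z)$, whose boundary measure is $\Sigma^t\geq0$. The growth bound follows from \eqref{Phi}, since each Herglotz function is $O((1+|z|^2)/|\Ima z|)$. It remains to check that $\Phi_t(-\kappa^2)\to0$ as $\kappa\to\infty$. For $V\in H^{-1}$, this follows from \eqref{uv}. For $V\in L^2_\loc$, it follows from the standard asymptotic $u_\kappa\to0$, which holds uniformly on $[0,t]$; see \cite{GS} or \cite[(2.13)]{KS2}.
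\end{proof}

\section{Lower Semicontinuity of the Entropy}\label{s4}

The next result adapts the semicontinuity argument of \cite{KS1} to infinite measures.

\begin{proposition}\label{P:lsc}
If $\rho_n\to\rho$ vaguely and $g\geq0$ is continuous, then $\int g\,d\Sigma\leq\liminf\int g\,d\Sigma_n$.
\end{proposition}

\begin{proof}
Vague convergence implies $\cN(E)\leq\liminf\cN_n(E)$, so Fatou's lemma handles the last term in \eqref{Sigma}. For the other two, it suffices to show that
\[
\int g\,[\phi(\delta)\,d\rho_0+d\rho_\sing]=\sup_{f\in C_c(\bbR)}\int g\,[(1-e^f)\,d\rho+f\,d\rho_0],
\]
since each functional on the right is vaguely continuous. The left side dominates because $(1-e^f)\delta+f\leq\phi(\delta)$ and $1-e^f\leq1$. For the reverse inequality, let $f_\infty=-\log\delta$, redefined as $-\infty$ on a $\rho_0$-null set carrying $\rho_\sing$. Insert $f=\chi_{[-n,n]}\max\{-n,\min\{n,f_\infty\}\}$. By monotone convergence, the resulting values increase to the left side. Each such $f$ is a bounded $(\rho+\rho_0)$-a.e.\ limit of continuous functions supported in a fixed compact set.
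\end{proof}

\section{Proof of Theorem~\ref{T:sum}}\label{s5}

We take the two directions in turn and then derive Theorem~\ref{T:main} for $s\leq0$.

\subsection*{$V\in H^{-1}\Rightarrow$ \eqref{fin} and \eqref{sum}}
First let $V\in C_c^\infty(0,\infty)$. Then $\rho_\sing$ consists of finitely many negative eigenvalues, and $\delta(k^2)=|f(k)|^{-2}$, where the Jost function $f$ is entire and equals $1+O(1/k)$ for real $k$. So \eqref{fin} holds. For $t$ beyond the support of $V$ we have $\Sigma^t=0$, and \eqref{step} becomes \eqref{sum}.

For general $V$, choose $V_n\in C_c^\infty(0,\infty)$ converging to $V$ in $H^{-1}$. Proposition~\ref{P:cont} applies, and Proposition~\ref{P:ric} shows that $u_{n,\kappa}\to u_\kappa$ in $L^2$ for large $\kappa$. For these $\kappa$, Proposition~\ref{P:lsc} gives
\[
\int\frac{d\Sigma(E)}{E+\kappa^2}\leq\lim_{n\to\infty}\|u_{n,\kappa}\|^2=\|u_\kappa\|^2 .
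\]
This proves \eqref{fin}, so Theorem~\ref{T:step} applies to $V$. Together with the last inequality, it shows that $\int(E+\kappa^2)^{-1}d\Sigma^t\to0$ as $t\to\infty$ when $\kappa$ is large. The same then holds whenever $-\kappa^2<\inf\supp\rho$, because these weights are comparable on $[\inf\supp\rho,\infty)$. Letting $t\to\infty$ in \eqref{step} gives \eqref{sum}.\qed

\subsection*{\eqref{fin} $\Rightarrow V\in H^{-1}$}
We use the following consequence of Gel'fand--Levitan theory, which is a special case of \cite[Theorem~6.1]{KS2}. \emph{A locally finite positive measure that obeys the Weyl condition and equals $\rho_0$ outside a compact set is the spectral measure of a potential in $L^2_\loc[0,\infty)$.} That potential is limit point, since the spectrum is not discrete.

Let $\rho_n$ equal $\rho$ on $(-\infty,n]$ and $\rho_0$ on $(n,\infty)$, and let $V_n$ be the corresponding potential. Then $\Sigma_n\leq\Sigma$. By Theorem~\ref{T:step}, for large $\kappa$,
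\[
\|u_{n,\kappa}\|^2\leq\beta(\kappa)^2:=\int\frac{d\Sigma(E)}{E+\kappa^2},
\]
and $\beta(\kappa)\to0$ as $\kappa\to\infty$. Since $L^1\subset H^{-1}$, \eqref{ric} shows that $V_n\in H^{-1}$, and \eqref{young} gives
\[
\|K_\kappa V_n\|=\|u_{n,\kappa}+K_\kappa(u_{n,\kappa}^2)\|\leq\beta(\kappa)+\kappa^{-1/2}\beta(\kappa)^2 .
\]
So a subsequence converges weakly to some $V\in H^{-1}$ and obeys the hypotheses of Proposition~\ref{P:cont}. As $\rho_n\to\rho$ vaguely, $\rho$ is the spectral measure of $V$.\qed

\subsection*{Theorem~\ref{T:main} for $-1\leq s\leq0$}
In this range, (i)--(iii) together say that $\int(1+|E|)^s\,d\Sigma<\infty$. By Theorem~\ref{T:sum}, the case $s=-1$ is done, and for the other cases we may assume that $\rho$ is the spectral measure of some $V\in H^{-1}$. By \eqref{K}, \eqref{uv}, and \eqref{sum},
\begin{equation}\label{asym}
\int\frac{d\Sigma(E)}{E+\kappa^2}=\frac{1+o(1)}{\pi}\int_0^\infty\frac{|\widehat V(k)|^2}{k^2+\kappa^2}\,dk\qquad(\kappa\to\infty).
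\end{equation}
Multiply by $\kappa^2$ and let $\kappa\to\infty$. We obtain $\Sigma(\bbR)=\frac14\|V\|^2$, where both sides may be infinite. This proves \eqref{L2} and the case $s=0$.

For $-1<s<0$, integrate \eqref{asym} against $\kappa^{1+2s}\,d\kappa$ over $(\kappa_1,\infty)$, with $\kappa_1$ large. The integral $\int_{\kappa_1}^\infty\kappa^{1+2s}(E+\kappa^2)^{-1}\,d\kappa$ is comparable to $(1+|E|)^s$ for $E\geq\inf\supp\rho$. Hence $\int(1+|E|)^s\,d\Sigma<\infty$ if and only if $V\in H^s$.\qed

\section{Harmonic Analysis Preliminaries}\label{s6}

From now on $s>0$ is fixed. We set $\eta=1/(8s+8)$ and choose integers $J$ and $M$ with
\begin{equation}\label{par}
\eta J\geq s+1,\qquad M\geq2J(2s+6).
\end{equation}
The scale $N$ runs over $1,2,4,\dots$. Constants implicit in $\lesssim$, $\approx$, and $O(\cdot)$ do not depend on $N$.

The goal of this section is to detect $H^s$ from the sine transform, one scale at a time. Define
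\[
R_N(E)=\frac{(E/N^2)^M}{\prod_{l=1}^{M+1}(E/N^2+l^2)},\qquad
\|F\|_N^2=\frac1\pi\int_0^\infty R_N(k^2)F(k)^2\,dk,
\]
and let $(\cdot,\cdot)_N$ be the associated inner product. For $E>0$, we have $R_N(E)\approx\min\{(E/N^2)^M,N^2/E\}$.

Let $\cP$ be the space of functions $q(z)=\sum_{j=1}^Jb_jz^{-j}$ with real $b_j$, and put $\tilde q(k)=kq(k^2)$. By scaling and the equivalence of norms in finite dimensions,
\begin{equation}\label{norms}
\|\tilde q\|_N\approx\|\tilde q\|_{L^2(N,2N)}\approx\|\tilde q\|_{L^2(N,\infty)}\approx N^{3/2}\max_j|b_j|N^{-2j}.
\end{equation}
For $f\in L^2$, we define the seminorm
\[
d_N(f)=\min_{q\in\cP}\|\widehat f-\tilde q\|_N .
\]
If $f\in H^{2J}$, integration by parts gives
\begin{equation}\label{parts}
\widehat f(k)=\sum_{j=1}^J\frac{(-1)^{j-1}f^{(2j-2)}(0)}{(2k)^{2j-1}}+\frac{\widehat{f^{(2J)}}(k)}{(-4k^2)^J},
\end{equation}
and so
\begin{equation}\label{jack}
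d_N(f)\lesssim N^{-2J}\|f^{(2J)}\| .
\end{equation}

\begin{proposition}\label{P:sob}
Let $0<\sigma\leq s$ and $f\in L^2$. Then $f\in H^\sigma$ if and only if $\sum_NN^{2\sigma}d_N(f)^2<\infty$.
\end{proposition}

\begin{proof}
We use the fact that $H^\sigma$ is the real interpolation space $(L^2,H^{2J})_{\sigma/2J,2}$, in both its $K$- and $J$-method descriptions \cite{BL,LM}. By \eqref{jack} and the bound $d_N(f)\lesssim\|f\|$, the quantity $d_N(f)$ is dominated by the $K$-functional of $f$ at $N^{-2J}$. This proves necessity.

For sufficiency, we first claim that if $F\in L^2$ and $\widehat F=\tilde q$ on $(2N,\infty)$ for some $q\in\cP$, then
\begin{equation}\label{bern}
\|F\|+N^{-2J}\|F^{(2J)}\|\lesssim\|\widehat F\|_{L^2(0,2N)}+\|\tilde q\|_{L^2(N,2N)}.
\end{equation}
By scaling, we may take $N=1$. Choose $g\in C_c^\infty[0,\infty)$, depending linearly on $q$, for which the sum in \eqref{parts} equals $\tilde q$. Then the $L^2$ norm of $(1+k^2)^J(\widehat F-\widehat g)$ is bounded by a multiple of the right side of \eqref{bern}. This controls the odd extension of $F-g$ in $H^{2J}(\bbR)$ and proves the claim.

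Now let $q_N$ be the minimizer for $d_N(f)$. Define $f_N$ by $\widehat f_N=\widehat f$ on $(0,N]$ and $\widehat f_N=\tilde q_N$ on $(N,\infty)$. Since $\|\tilde q_N\|_N\leq\|\widehat f\|_N\to0$, \eqref{norms} shows that $f_N\to f$ in $L^2$. The sine transform of $F_N=f_{2N}-f_N$ is
\[
(\widehat f-\tilde q_N)\chi_{(N,2N]}+(\tilde q_{2N}-\tilde q_N)\chi_{(2N,\infty)} .
\]
Both $R_N(k^2)$ and $R_{2N}(k^2)$ are $\approx1$ on $(N,2N)$, so \eqref{bern} gives
\[
\|F_N\|+N^{-2J}\|F_N^{(2J)}\|\lesssim d_N(f)+d_{2N}(f).
\]
Also $f_1\in H^{2J}$, by \eqref{bern}. The $J$-method now shows that $f=f_1+\sum_NF_N$ lies in $H^\sigma$.
\end{proof}

\section{A Relative Sum Rule}\label{s7}

Throughout this section, $V\in H^\sigma$ for some $0\leq\sigma\leq s$, and constants may depend on $V$. By Section~\ref{s5}, $\Sigma$ is finite and the function $Q$ of Theorem~\ref{T:main} is in $L^2$. Put
\[
S_N=\int_{[1,\infty)}R_N\,d\rho_\sing .
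\]
We will show that $V$ and the spectral data have the same size at scale $N$, up to an error that is smaller than our hypothesis on $V$ would suggest.

\begin{theorem}\label{T:comp}
For all large $N$,
\begin{align*}
d_N(Q)^2+S_N&\lesssim d_N(V)^2+N^{-2\sigma-3/4},\\
d_N(V)^2&\lesssim d_N(Q)^2+S_N+N^{-2\sigma-3/4}.
\end{align*}
\end{theorem}

Let $N$ be large, write $R=R_N$, and set
\[
L=N^{1-\eta},\qquad r=N^{2-1/(2J)},\qquad\omega=L^{-\sigma},\qquad\veps=N^{-1}\omega^2 .
\]
By the choice of $\eta$ and \eqref{par}, we have $L^2/r\to0$ and
\begin{equation}\label{eps}
(L/N)^{2J}\leq N^{-2s-2},\qquad N^{-2s-1}\leq\veps\leq N^{-2\sigma-3/4}.
\end{equation}
Fix an extension of $V$ in $H^\sigma(\bbR)$. Let $U$ be the restriction to the half-line of its part with frequencies in $[-L,L]$, and let $W=V-U$. Then
\begin{equation}\label{U}
\|W\|\lesssim\omega,\qquad\|U^{(i)}\|\lesssim L^i,\qquad\|U^{(i)}\|_\infty\lesssim L^{i+1/2}.
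\end{equation}

Our first step is to solve the Riccati equation for $U$ approximately. We take
\[
G(x,z)=1+\sum_{j=1}^Jg_j(x)z^{-j},\qquad y=\frac{\kappa(G-1)+\frac12G'}{G},\qquad z=-\kappa^2,
\]
where primes denote derivatives in $x$. A direct computation gives
\begin{equation}\label{yric}
y'-2\kappa y+y^2=U+e,\qquad e=\frac{2GG''-G'^2+4z(G^2-1)-4UG^2}{4G^2}.
\end{equation}

\begin{lemma}\label{L:wkb}
There are real functions $g_j$ such that, for $|z|\geq L^2$ and $i=0,1$,
\begin{equation}\label{G}
\|\partial_x^i(G-1)\|\lesssim\frac{L^i}{|z|},\qquad\|\partial_x^i(G-1)\|_\infty\lesssim\frac{L^{i+1/2}}{|z|},\qquad\|e\|\lesssim\Bigl(\frac{L^2}{|z|}\Bigr)^J .
\end{equation}
\end{lemma}

\begin{proof}
For $0\leq j<J$, the coefficient of $z^{-j}$ in the numerator of $e$ is $8g_{j+1}$ plus a polynomial in $U$, $g_1,\dots,g_j$, and their derivatives. Choose $g_1=U/2,g_2,\dots,g_J$ in turn so that these coefficients vanish. Give $U^{(i)}$ the weight $i+2$. Then $g_j$ is a differential polynomial in $U$ of weight $2j$. The remaining coefficients of the numerator, those of $z^{-j}$ with $J\leq j\leq2J$, have weight $2j+2$. By \eqref{U}, a monomial of weight $n\geq2$ has $L^2$ norm $O(L^{n-2})$ and supremum $O(L^{n-3/2})$. This gives the first two bounds. In particular $|G-1|\lesssim L^{-3/2}$, and the third bound follows.
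\end{proof}

Put $w=u_\kappa-y$ and $\gamma(z)=G(0,z)$, so that $\gamma-1\in\cP$. We will use $w$ only at the poles of $R$, namely $z_l=-l^2N^2$ with $1\leq l\leq M+1$.

\begin{lemma}\label{L:lin}
At each $z=z_l$,
\[
\int_0^\infty Gw^2\,dx=\|K_\kappa W\|^2+O(N^{-7/2}\omega^2),\qquad w(0)=K_\kappa W(0)+O(N^{-2}\omega).
\]
\end{lemma}

\begin{proof}
Here $\kappa\approx N$. By Proposition~\ref{P:ric}, \eqref{young}, and \eqref{G}, both $\|u\|_\infty$ and $\|y\|_\infty$ are $O(N^{-1/2})$, and $w\in L^2$. Subtracting \eqref{yric} from \eqref{ric} gives
\[
w=K_\kappa(W+f),\qquad f=-e-(u+y)w .
\]
By \eqref{eps} and \eqref{G}, $\|e\|\lesssim N^{-3/2}\omega$. Thus $\|w\|\lesssim N^{-1}\omega+N^{-3/2}\|w\|$. It follows that $\|w\|\lesssim N^{-1}\omega$, and then that $\|f\|\lesssim N^{-3/2}\omega$. Both claims now follow from \eqref{young} and $|G-1|\lesssim N^{-3/2}$.
\end{proof}

The same two quantities have exact expressions in terms of the spectral data. Write $\Phi(z)=\int(E-z)^{-1}\,d\Sigma(E)$.

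\begin{proposition}[Relative Sum Rule]\label{P:rel}
At each $z=z_l$,
\begin{align}
\int_0^\infty Gw^2\,dx&=\Phi+(\gamma-1)m+\kappa\log\gamma+\Lambda,\label{rel}\\
w(0)&=m+\frac\kappa\gamma-\frac{G'(0,z)}{2\gamma},\label{w0}
\end{align}
where $\Lambda$ is analytic and $O(1/|z|)$ on $|z|\geq L^2$.
\end{proposition}

\begin{proof}
Equation \eqref{w0} follows from $u(0)=m+\kappa$. Next, expand $Gw^2$ and use \eqref{ric} to rewrite the term $(G-1)u^2$. The result is
\[
Gw^2-u^2=-[(G-1)u]'+\kappa[G-\log G]'+(G-1)V+\frac{\frac14G'^2-z(G-1)^2}{G}.
\]
Let $\Lambda(z)$ be the integral of the last two terms. It has the stated properties by \eqref{G}. Both $u$ and $G-1$ lie in $H^1$, so integrating and applying \eqref{sum} gives \eqref{rel}.
\end{proof}

To localize these identities to energies near $N^2$, we use the partial fraction expansion $R(E)=N^2\sum_lc_l(E-z_l)^{-1}$, in which the $c_l$ do not depend on $N$. For a function $F$ of $z$, define
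\[
\langle F\rangle=N^2\sum_{l=1}^{M+1}c_lF(z_l).
\]

\begin{lemma}\label{L:res}
{\rm(a)} For every $q\in\cP$,
\begin{gather*}
\langle\Phi\rangle=\int R\,d\Sigma,\qquad\langle qm\rangle=\int qR\,d\rho,\\
\bigl\langle\|K_\kappa W\|^2\bigr\rangle=\|\widehat W\|_N^2,\qquad\bigl\langle q\,K_\kappa W(0)\bigr\rangle=-2(\tilde q,\widehat W)_N .
\end{gather*}

{\rm(b)} If $F$ is analytic and $O(1)$ on $|z|\geq r$ and vanishes at infinity, then
\[
\langle F\rangle=O(\veps),\qquad\langle\kappa F\rangle=-\int_r^\infty RF\,d\rho_0+O(\veps).
\]

{\rm(c)} If $F(E)=O((N^2/|E|)^{2J})$ on $[-r,r]$ and $\mu$ is a positive measure with $\mu([-r,r])=O(N^4)$, then $\int_{[-r,r]}|RF|\,d\mu=O(\veps)$. In particular, one may take $\mu=\rho$, $\rho_0$, or any fixed finite measure.
\end{lemma}

\begin{proof}
(a) The rational function $qR$ is $O(E^{-2})$ at infinity, and its only poles are the simple poles at the $z_l$. Hence $\langle q\rangle=0$ and $\langle q(z)(E-z)^{-1}\rangle=q(E)R(E)$. Now use \eqref{m} and \eqref{K}.

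(b) Apply the residue theorem to $RF$ on $\{|z|>r\}$, and to $\kappa RF$ on the same region slit along $[r,\infty)$. Since $\kappa(k^2\pm i0)=\mp ik$, the slit contributes the stated integral. For $|z|\leq r$, we have $|R(z)|\lesssim(|z|/N^2)^M$. So the circle $|z|=r$ contributes $O(r^{3/2}(r/N^2)^M)$, which is $O(\veps)$ by \eqref{par} and \eqref{eps}.

(c) The integral is $O(N^4(r/N^2)^{M-2J})=O(N^{-2s-1})$. The hypothesis holds for $\rho$ because $\int(1+E^2)^{-1}\,d\rho<\infty$.
\end{proof}

Call $q\in\cP$ \emph{admissible} if $\|\tilde q\|_N\leq C_0\omega$. The constant $C_0$ will be chosen at the end, and implicit constants may depend on it. For admissible $q$, \eqref{norms} and \eqref{G} give
\begin{equation}\label{q}
|q(z_l)|\lesssim N^{-3/2}\omega,\qquad|q(z)|+|\gamma(z)-1|\lesssim N^{-1}\quad\text{for }|z|\geq r.
\end{equation}
Moreover, $q$ and $\gamma-1$ are $O((N^2/|z|)^J)$ for $|z|\leq r$, so Lemma~\ref{L:res}(c) applies to them and to their products. With $p=\gamma+q$, we define the localized entropy
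\[
\cE(q)=\int_{[r,\infty)}R\,[\phi(p\delta)\,d\rho_0+p\,d\rho_\sing].
\]
The next two propositions compare it first with $V$ and then with $Q$.

\begin{proposition}\label{P:V}
For admissible $q$, we have $\cE(q)=\|\widehat W-\tilde q\|_N^2+O(\veps)$.
\end{proposition}

\begin{proof}
Apply $\langle\cdot\rangle$ to \eqref{rel}. By Lemmas~\ref{L:lin} and~\ref{L:res},
\[
\|\widehat W\|_N^2=\int_{[r,\infty)}R\,[d\Sigma+(\gamma-1)\,d\rho-\log\gamma\,d\rho_0]+O(\veps).
\]
Since $\phi(\delta)+(\gamma-1)\delta-\log\gamma=\phi(\gamma\delta)$, the integral is $\cE(0)$. For general $q$,
\[
\cE(q)-\cE(0)=\int_{[r,\infty)}qR\,[d\rho-\gamma^{-1}d\rho_0]+\int_r^\infty R\,\phi(1+q/\gamma)\,d\rho_0 .
\]
By \eqref{w0} and Lemma~\ref{L:res}, the first integral is $\langle q\,w(0)\rangle+O(\veps)$. By Lemma~\ref{L:lin}, \eqref{q}, and Lemma~\ref{L:res}(a), this equals $-2(\tilde q,\widehat W)_N+O(\veps)$. In the second integral, $\phi(1+q/\gamma)=\frac12q^2(1+O(N^{-1}))$ by \eqref{q}. So that integral is $\|\tilde q\|_N^2+O(\veps)$. Adding the three terms completes the square.
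\end{proof}

\begin{proposition}\label{P:Q}
There is a $q_0\in\cP$, independent of $C_0$, such that for all admissible $q$,
\[
\cE(q)+\veps\approx\|\widehat Q-\tilde q_0-\tilde q\|_N^2+S_N+\veps .
\]
\end{proposition}

\begin{proof}
Uniformly in $p\in[\frac12,2]$ and $t>0$, we have $\phi(pt)\approx[h(t)-h(1/p)]^2$. Indeed, both sides vanish only at $t=1/p$, where they vanish to exactly second order, and they are comparable as $t\to0$ and as $t\to\infty$. Therefore
\begin{equation}\label{hell}
\cE(q)\approx\int_{\sqrt r}^\infty R(k^2)\bigl|\widehat Q(k)-k\,h(1/p(k^2))\bigr|^2\,dk+\int_{[r,\infty)}R\,d\rho_\sing .
\end{equation}

The function $h(1/\gamma(z))$ is analytic and $O(1)$ on $|z|\geq L^2$, and it vanishes at infinity. Let $q_0$ consist of the first $J$ terms of its Laurent series. By Cauchy's estimates, the $j$th coefficient is $O(L^{2j})$, and the remainder is $O((L^2/|z|)^{J+1})$ for $|z|\geq r$. The derivative of $p\mapsto h(1/p)$ at $p=1$ is $1$. So \eqref{q} gives, for $k^2\geq r$,
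\[
k\,h(1/p(k^2))=\tilde q_0(k)+\tilde q(k)+O\bigl(N^{-1}|\tilde q(k)|\bigr)+O\bigl(k(L/k)^{2J+2}\bigr).
\]
The squares of the $\|\cdot\|_N$ norms of the two errors are $O(N^{-2}\omega^2)$ and $O(N^3(L/N)^{4J})$. Both are $O(\veps)$, by \eqref{eps}. Substitute this into \eqref{hell}. By Lemma~\ref{L:res}(c), restoring the energies below $r$ then changes each integral by $O(\veps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:comp}]
Put $Y=\widehat Q-\tilde q_0$. By the last two propositions,
\begin{equation}\label{both}
\|Y-\tilde q\|_N^2+S_N+\veps\approx\|\widehat W-\tilde q\|_N^2+\veps
\end{equation}
for all admissible $q$. We know that $\|\widehat W\|_N\lesssim\omega$. The case $q=0$, in which $C_0$ plays no role, then gives $\|Y\|_N\lesssim\omega$. So we can choose $C_0$, independent of $N$, such that the orthogonal projections of both $\widehat W$ and $Y$ onto $\{\tilde q:q\in\cP\}$ are admissible. Inserting each of them in \eqref{both} gives
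\[
d_N(Q)^2+S_N+\veps\approx d_N(W)^2+\veps .
\]
Finally, \eqref{jack} and \eqref{U} show that $|d_N(V)-d_N(W)|\leq d_N(U)\lesssim(L/N)^{2J}$. The theorem now follows from \eqref{eps}.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{s8}

Only the case $s>0$ remains. Each side of the equivalence implies its counterpart for $s=0$. By Section~\ref{s5}, we may therefore assume that $\rho$ is the spectral measure of some $V\in L^2$. Then (i) holds, $Q\in L^2$, and $\rho_\sing$ is finite. Since $M>s$, we have $\sum_NN^{2s}R_N(E)\approx E^s$ for $E\geq1$. By this and Proposition~\ref{P:sob}, conditions (ii) and (iii) together are equivalent to
\begin{equation}\label{last}
\sum_NN^{2s}\bigl[d_N(Q)^2+S_N\bigr]<\infty .
\end{equation}

\subsection*{$V\in H^s\Rightarrow$ \eqref{last}}
This follows from Proposition~\ref{P:sob} and the first inequality of Theorem~\ref{T:comp}, with $\sigma=s$.

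\subsection*{\eqref{last} $\Rightarrow V\in H^s$}
Suppose we know that $V\in H^\sigma$ for some $0\leq\sigma<s$, and let $\sigma'=\min\{s,\sigma+\frac14\}$. The second inequality of Theorem~\ref{T:comp} gives $\sum_NN^{2\sigma'}d_N(V)^2<\infty$. So $V\in H^{\sigma'}$, by Proposition~\ref{P:sob}. Starting from $\sigma=0$, we reach $\sigma=s$ in finitely many steps.\qed

\end{document}
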